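\documentclass[12pt]{article}

\title{Exceptional times and sharp noise sensitivity\\ for the planar FK-Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand\Ann{{\rm Ann}}
\newcommand\Cov{{\rm Cov}}
\newcommand\Var{{\rm Var}}
\newcommand\inn{{\rm in}}
\newcommand\out{{\rm out}}
\newcommand\calC{\mathcal{C}}
\newcommand\calE{\mathcal{E}}
\newcommand\calF{\mathcal{F}}
\newcommand\calG{\mathcal{G}}
\newcommand\calO{\mathcal{O}}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbE{\mathbb{E}}
\newcommand\bbP{\mathbb{P}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\ep{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\ind{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
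\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Critical FK-Ising percolation on $\bbZ^2$ almost surely has no infinite cluster. We prove that, under its stationary heat-bath dynamics, an infinite cluster appears on a set of times of Hausdorff dimension exactly $10/13$. We also prove that crossing events at scale $n$ are noise sensitive, and that they decorrelate at the time $n^{-13/24+o(1)}$ at which the first pivotal edge is updated.

For Bernoulli percolation, the corresponding results are due to Garban, Pete and Schramm. We replace their Fourier analysis by two identities for the fermionic observable, which remain valid when an arbitrary set of edges is revealed.
\end{abstract}

\section{Introduction}

At the critical point of a planar percolation model with a continuous phase transition, all clusters are finite. If the configuration evolves under a stationary dynamics, an infinite cluster may still appear at some \emph{exceptional times}. Whether it does should be decided by a comparison of arm exponents: the one-arm exponent measures the cost of a long connection, and the four-arm exponent measures how quickly connections are renewed. This picture presupposes that large-scale connections forget their past as soon as their pivotal edges have been updated, a property called \emph{sharp noise sensitivity}. We establish it for a critical model with long-range dependence.

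Let $\phi$ be the FK-percolation measure on $\bbZ^2$ with cluster weight $q=2$ and critical edge weight $p=\sqrt2/(1+\sqrt2)$. In the \emph{heat-bath dynamics}, each edge is updated at rate one. It becomes open with probability $p$ if its endpoints are connected without using it, and with probability $p/(2-p)$ otherwise. We write $(\omega_t)_{t\ge0}$ for the stationary process with marginal $\phi$; see Section~\ref{sec:background} for details.

Set $\La_n=[-n,n]^2$ and $\Ann(r,R)=\La_R\setminus\La_r$. Let $A_1(r,R)$ be the event that an open path crosses $\Ann(r,R)$, and $A_{2k}(r,R)$ the event that it is crossed by $2k$ paths which are alternately primal and dual. Write $\pi_k(r,R)=\phi[A_k(r,R)]$ and $\pi_k(R)=\pi_k(1,R)$. It is known \cite{DHN,Wu} that $\pi_1(r,R)\asymp(r/R)^{\alpha_1}$ and $\pi_4(R)=R^{-\alpha_4+o(1)}$, with $\alpha_1=1/8$ and $\alpha_4=35/24$.

\begin{theorem}\label{thm:dim}
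Almost surely, the set of times $t$ at which $\omega_t$ contains an infinite cluster has Hausdorff dimension
\[
1-\frac{\alpha_1}{2-\alpha_4}=\frac{10}{13}.
\]
\end{theorem}

A crossing event at scale $n$ has on average about $n^2\pi_4(n)$ pivotal edges. The associated time scale is
\[
\tau_n=\frac1{n^2\pi_4(n)}=n^{-13/24+o(1)}.
\]

\begin{theorem}\label{thm:noise}
Fix integers $a,b\ge1$ and let $h_n$ be the indicator that $[0,an]\times[0,bn]$ is crossed horizontally by an open path. As $n\to\infty$,
\begin{align*}
\Cov\big(h_n(\omega_0),h_n(\omega_{t_n})\big)&\to0&&\text{if }t_n/\tau_n\to\infty,\\
\bbP\big[h_n(\omega_0)\ne h_n(\omega_{t_n})\big]&\to0&&\text{if }t_n/\tau_n\to0.
\end{align*}
\end{theorem}

The upper bound on the dimension and the second line of Theorem~\ref{thm:noise} are first-moment estimates. The content of the theorems lies in the other two statements.

Both rest on a static result. Hide each edge independently with probability $\ep\gg\tau_n$ and reveal all the others. We show that the conditional probability $M$ of a crossing is then almost deterministic. Let $v_e$ be the conditional covariance between the crossing and a hidden edge $e$. The quantity $\bbE\sum_ev_e^2$ is controlled by the derivative of $\Var(M)$ in $\log\ep$, so it is small for most $\ep$. The difficulty is to deduce that $\Var(M)$ is small. For a product measure one would use the Efron--Stein inequality. Here the revealed edges have long-range correlations, and a box of size $r$ has influence $r/n$, which is exactly the borderline order.

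We write the crossing indicator as a sum of local terms built from the fermionic observable. After coarse-graining, this gives an inequality of the form
\[
\Var(M)\lesssim\Big(\bbE\sum_ev_e|\zeta_e|^2\Big)^{1/2}\Big(\bbE\sum_ev_e^2\Big)^{1/4}+\text{small terms},
\]
where $\zeta_e$ is the conditional expectation of the observable at $e$. The first sum is proportional to the area of a quadrilateral with sides of length at most one, whatever the revealed configuration. For Theorem~\ref{thm:dim}, we then build an infinite arm scale by scale, by modifying hidden edges only.

\begin{remark}
The area identity is specific to $q=2$, and we claim nothing for other cluster weights. The values of $\alpha_1$ and $\alpha_4$ are only used to compute the numbers $13/24$ and $10/13$.
\end{remark}

Dynamical percolation was introduced in \cite{HPS} and noise sensitivity in \cite{BKS}. Schramm and Steif \cite{SS} proved that exceptional times exist on the triangular lattice. Garban, Pete and Schramm \cite{GPS} proved sharp noise sensitivity and computed the dimension $31/36$. Garban and Steif \cite{GS} isolated a strict inequality between the one-arm and two-arm exponents as the static input of the Schramm--Steif method. It was proved by Radhakrishnan and Tassion \cite{RT} for $q=1$ and by Gassmann and Manolescu \cite{GM} for $1\le q\le4$. The dynamical part of these methods, however, requires a product measure. Tassion and Vanneuville \cite{TV1} found a non-spectral proof of the result of \cite{GPS}, from which we borrow the idea of integrating in the noise parameter. They later treated the high-temperature Ising model \cite{TV2}.

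The study of the critical FK dynamics goes back to unpublished work of Garban and Pete, to whom, as far as we know, the first-moment bounds are due. Conjectures on its noise sensitivity and its exceptional times are discussed in \cite{DGP} (see in particular the preprint version). We use the observable of Smirnov \cite{Smi} and Chelkak--Smirnov \cite{CS}, and the quadrilateral above is the image of Chelkak's s-embedding \cite{Che}.\\

\noindent\textbf{Organisation of the paper:} Section~\ref{sec:background} gathers known facts, and Section~\ref{sec:fermion} proves the identities for the observable. In Section~\ref{sec:good} we define good boxes and show that bad ones are rare. The static result is proved for the connection between two boundary points in Section~\ref{sec:two}, and for general crossings in Section~\ref{sec:general}. The theorems are deduced in Section~\ref{sec:main}.

\section{Background on FK-percolation}\label{sec:background}

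We refer to \cite{Gri} for the general theory. For a finite graph $G$ with boundary conditions $\xi$, the critical FK-Ising measure $\phi_G^\xi$ gives $\omega$ a weight proportional to $\sqrt2^{\,|\omega|}\,2^{k(\omega^\xi)}$. Here $|\omega|$ counts open edges and $k(\omega^\xi)$ counts clusters after wiring. Free boundary conditions are denoted by $0$.

By an \emph{FK measure} we mean such a measure, possibly conditioned on the states of some edges, which we call \emph{pinned}. A box is \emph{unpinned} if it lies in the interior of $G$ and contains no pinned edge. A box is \emph{open} (resp.\ \emph{closed}) if all its edges are. We write $\La_r(z)=z+\La_r$, identify edges with their midpoints and ignore integer parts. The symbols $\lesssim$ and $\asymp$ hide positive constants.\\

\noindent\textbf{Monotonic properties.} FK measures have finite energy and satisfy the spatial Markov property and the FKG inequality. They are increasing in the boundary conditions and in the pinned states. Revealing edges one at a time shows that, if $g,h$ are increasing and $\calG$ is generated by an exploration, then
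\begin{equation}\label{eq:FKG}\tag{FKG}
0\le\bbE[\Cov(g,h\,|\,\calG)]\le\Cov(g,h).
\end{equation}

\noindent\textbf{Mixing.} In unpinned regions, FK measures satisfy the Russo--Seymour--Welsh (RSW) estimates \cite{DHN}. Let $\nu$ be an FK measure for which $\La_R$ is unpinned, and let $R\ge2r$. If $A$ depends on $\La_r$ and $B$ on $\La_R^c$, then
\begin{equation}\label{eq:MIX}\tag{MIX}
\nu[A\cap B]\asymp\nu[A]\nu[B]\qquad\text{and}\qquad|\nu[A\cap B]-\nu[A]\nu[B]|\lesssim\tfrac rR\,\nu[A]\nu[B].
\end{equation}
The rate $r/R$ follows from \cite[Theorem 1.6(ii),(v)]{DM} and the energy density asymptotics of~\cite{HS}.\\

\noindent\textbf{Arm events.} The probabilities $\pi_k$ are quasi-multiplicative, and for some $c>0$,
\begin{equation}\label{eq:arms}
(r/R)^{2-c}\lesssim\pi_4(r,R)\lesssim(r/R)^{1+c},\qquad\pi_6(r,R)\lesssim(r/R)^{2+c}.
\end{equation}
Three alternating arms confined to a half-plane have probability $\lesssim(r/R)^2$. See \cite{CDH,DMT} and \cite[Theorem 1.6(iv)]{DM}.\\

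\noindent\textbf{Flower domains.} Explore all interfaces of $\Ann(r,R)$ which start on $\partial\La_R$. The unexplored component containing $\La_r$ is the \emph{flower domain} from $\La_R$ to $\La_r$ \cite{DM}. Its boundary is made of primal and dual \emph{petals}. It is $\eta$-\emph{separated} if the endpoints of the petals are at mutual distance at least $\eta r$. For $R\ge(1+\delta)r$, this holds with probability at least $1-\delta$ once $\eta$ is small in terms of $\delta$.

We need two facts about separated flower domains. First, suppose that there are exactly four petals. Let $\calC$ be the event that the two primal ones are connected inside the domain, and let $e$ be the central edge. By \cite[Section 4]{DM}, given the exterior of the domain,
\begin{equation}\label{eq:boost}
\Cov(\ind_\calC,\omega_e)\ge c(\eta)/r.
\end{equation}
Second, four alternating petals can be connected to an edge of $\La_{r/2}$ with probability at least $c(\eta)\pi_4(r)$; this is the usual arm-separation \cite{CDH,GMM}. Write $A_4(e,b)$ for the four-arm event from $e$ to $\partial\La_b$. Exploring the flower domain from $\La_a$ to $\La_{a-\delta s}$ gives the following. For $\delta\in(0,1)$ there is $\kappa_\delta>0$ such that
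\begin{equation}\label{eq:sep}
\nu[B\cap A_4(e,b)]\ge\kappa_\delta\,\pi_4(s)\big(\nu[B\cap A_4(a-\delta s,b)]-\delta\big)
\end{equation}
whenever $s$ is large, $8s\le a\le16s$, $b\ge2a$, $e\in\La_s$, the box $\La_{2b}$ is unpinned and $B$ depends on $\La_a^c$.\\

\noindent\textbf{Heat-bath dynamics.} The dynamics on $\La_N$ is reversible for $\phi_N:=\phi^0_{\La_N}$. We write $P_t$ for its semigroup. Its Dirichlet form is comparable to
\[
\calE(g)=\sum_e\phi_N[(\nabla_eg)^2],
\]
where $\nabla_eg$ is the change of $g$ when $e$ is flipped. Drive the stationary dynamics on all boxes by the same Poisson clocks and uniform variables. They then increase with $N$, and $(\omega_t)$ is their limit \cite[Chapter 8]{Gri}. On any bounded space-time region, they agree with $(\omega_t)$ for $N$ large.\\

\noindent\textbf{Influence of a box.} A box is \emph{pivotal} for $g$ if $g$ takes different values when the box is made open and when it is made closed.

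\begin{lemma}\label{lem:inf}
Let $\nu$ be an FK measure for which $\La_R$ is unpinned, and let $g$ be increasing with values in $[0,1]$. Assume that $\nu[\La_t\text{ is pivotal}]\lesssim(t/R)^{1+c}$ for $t\le R$. Then, for any fixed set $P$ of edges outside $\La_r$,
\[
\nu\Big[\nu[g\,|\,\omega_P,\La_r\text{ open}]-\nu[g\,|\,\omega_P,\La_r\text{ closed}]\Big]\lesssim r/R.
\]
\end{lemma}

By \eqref{eq:arms}, the assumption holds if $g$ depends on $\La_R$ only through the connections that $\La_R$ induces on its boundary.

\begin{proof}
Both conditional expectations increase with $\omega_P$, so by monotonicity it suffices to treat $P=\emptyset$. Let $g_t$ be $g$ evaluated with $\La_t$ open, and write
\[
g=g_R-\sum_t(g_{2t}-g_t)-(g_{2r}-g),
\]
with dyadic $t\in[2r,R/2]$. By \eqref{eq:MIX}, conditioning on $\La_r$ changes the expectations of these terms by $O(r/R)$, $O((r/t)(t/R)^{1+c})$ and $O((r/R)^{1+c})$ respectively. Sum over $t$.
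\end{proof}

\section{Two identities for the fermionic observable}\label{sec:fermion}

Let $Q$ be a box and $x_1,x_2$ two distinct vertices of $\partial Q$. Let $f$ be the indicator that they are connected, and let $\mu$ be proportional to $\sqrt2^{\,f}\phi_Q^0$. This is the marginal of the FK measure with one additional edge $x_1x_2$, so Section~\ref{sec:background} applies to it. In this section, $\nu$ is $\mu$ with an arbitrary set of edges pinned.

The points $x_1,x_2$ split the outer face into two dual vertices. Every edge is then the diagonal of a quadrangle with two primal and two dual vertices, and these quadrangles tile a disc. Their sides are called \emph{corners}. Interfaces cross each corner once, and we orient them with the primal vertex on their left. Each edge has two incoming and two outgoing corners, and so does the disc. The interfaces of $\omega$ form two paths and some loops, and $\mu[\omega]$ is proportional to $\sqrt2^{\,\#\text{loops}}$.

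Draw the interfaces smoothly, except for a turn of $\pm\pi/2$ at each edge. At each corner, fix a determination of the argument of their direction. When a corner $c$ is followed by $c'$, the determination continued from $c$ differs from that at $c'$ by $2\pi k$, and we give this passage the sign $(-1)^k$. The product of the signs along any loop is $-1$.

For a function $X$ on corners, let $X_e^\inn,X_e^\out\in\bbC^2$ be its values around $e$. We say that $X$ \emph{follows} $\omega$ if it is multiplied by the sign at each passage of an interface of $\omega$. This reads $X_e^\out=U_e^{\omega_e}X_e^\inn$ for two signed permutation matrices $U_e^0,U_e^1$. Both passages turn left if $e$ is closed and right if $e$ is open, so the four signs at $e$ have product $-1$. Hence
\[
J_e:=(U_e^0)^{-1}U_e^1=\pm\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
and $O_e:=(1+J_e)/\sqrt2$ is a rotation with $O_e^2=J_e$. In computations at a single edge we change signs and order so that $U_e^0=1$ and $J_e(x,y)=(y,-x)$.

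The winding of a simple path between two boundary points of a disc is deterministic. The values of such an $X$ on the boundary therefore satisfy $X^\out=U^fX^\inn$ for two matrices $U^0,U^1$. Define $J$ and $O$ from them as above. If $e$ is pivotal for $f$, the signed permutation mapping $X^\inn$ to $X_e^\inn$ conjugates $J$ to $J_e$.

Set $x\wedge y={\rm Im}(\bar xy)$ and, for $\xi,\eta\in\bbC^2$, set $[\xi,\eta]=\xi_1\wedge\eta_1+\xi_2\wedge\eta_2$. This bracket is invariant under real orthogonal matrices. Fix $\xi=(1,\pm i)$ with $[\xi,J\xi]=2$.

\begin{definition}
The observable $X=X(\cdot\,;\omega)$ is the function that follows $\omega$, vanishes on loops and satisfies $X^\inn=O^{-f}\xi$.
\end{definition}

Note that $|X(c)|\le1$. Set $Y=\nu[X]$ and, for $e$ unpinned,
\[
\zeta_e=\nu[(1-\omega_e)X_e^\inn],\qquad v_e=\Cov_\nu(f,\omega_e).
\]

\begin{lemma}\label{lem:prop}
If $e$ is unpinned, then $\nu[\omega_eX_e^\inn]=O_e^{-1}\zeta_e$. Consequently,
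\begin{equation}\label{eq:prop}
Y_e^\inn=(1+O_e^{-1})\zeta_e\qquad\text{and}\qquad Y_e^\out=U_e^0O_eY_e^\inn.
\end{equation}
\end{lemma}

\begin{proof}
This is the argument of \cite{Smi}. By conditioning, we may assume that $e$ is the only unpinned edge. If no path visits $e$, both sides vanish. If both paths do, then $e$ is pivotal, its two states have equal weight, and the claim follows from $X^\inn=O^{-f}\xi$.

Otherwise one path visits $e$. Say that it arrives first through the first incoming corner, with value $x$. In one of the two states a loop is detached, which multiplies the weight by $\sqrt2$. Since this loop has sign $-1$, the values of $X_e^\inn$ for $e$ closed and open are $(x,0)$ and $(x,x)$ if the loop appears when $e$ is closed. They are $(x,-x)$ and $(x,0)$ if it appears when $e$ is open. The claim holds in both cases.
\end{proof}

\begin{lemma}[Green identity]\label{lem:green}
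Set $D_e=[X_e^\out,Y_e^\out]-[X_e^\inn,Y_e^\inn]$. For $e$ unpinned, $D_e$ has mean zero given all other edges. Moreover,
\begin{equation}\label{eq:green}
f-\nu[f]=-\frac1{\sqrt8}\sum_{e\text{ unpinned}}D_e\qquad\text{and}\qquad v_e=\tfrac12[\zeta_e,J_e\zeta_e].
\end{equation}
\end{lemma}

\begin{proof}
Both $Y$ and the conditional expectation of $X$ given the other edges satisfy the second relation of \eqref{eq:prop}. Since $U_e^0O_e$ is orthogonal, $D_e$ has conditional mean zero. Likewise $D_e=0$ if $e$ is pinned.

The sum of all $D_e$ telescopes to $[X^\out,Y^\out]-[X^\inn,Y^\inn]$. With $m=\nu[f]$, we have $Y^\inn=(1-m+mO^{-1})\xi$ and $Y^\out=U^0(1-m+mO)\xi$. As $O-O^{-1}=\sqrt2J$, the sum equals $\sqrt8\,m$ if $f=0$ and $\sqrt8\,(m-1)$ if $f=1$. This is the first identity.

Multiply it by $1-\omega_e$ and take expectations. Only the term $e$ survives, so
\[
\sqrt8\,v_e=\nu[(1-\omega_e)D_e]=[\zeta_e,(O_e-O_e^{-1})\zeta_e].\qedhere
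\]
\end{proof}

\begin{lemma}[Area identity]\label{lem:area}
Uniformly in the pinned edges, $\sum_{e\text{ unpinned}}v_e|\zeta_e|^2\lesssim1$.
\end{lemma}

\begin{proof}
At every edge, $Y_e^\out$ is the image of $Y_e^\inn$ by a real orthogonal matrix. So there is a function $\Phi$ with $\Phi(v)-\Phi(u)=Y(c)^2$ for each corner $c$ joining a primal vertex $v$ to a dual vertex $u$. This is the s-embedding of \cite{Che}.

The image of a pinned quadrangle has zero signed area. If $e$ is unpinned and $Y_e^\inn=(x,y)$, the image of its quadrangle has diagonals $\pm\frac12(x^2-y^2)-xy$. Up to a sign which is the same for all edges, its signed area is
\[
\tfrac12(|x|^2+|y|^2)\,x\wedge y.
\]
The matrix $1+O_e^{-1}$ is $2\cos(\pi/8)$ times a rotation. By \eqref{eq:prop} and \eqref{eq:green}, this area is thus a fixed multiple of $v_e|\zeta_e|^2$. The signed areas add up to that of the image of the boundary, a quadrilateral with sides of length at most one.
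\end{proof}

A \emph{screen} is a Jordan curve made of pinned open edges, duals of pinned closed edges, and corners. If a screen has at most two corners, its inside is attached to the rest through at most one cluster. The inside is then independent of the outside and does not affect connections there.

The inside $K$ of a screen with four corners is called a \emph{cell}. We only consider cells lying in the interior of $Q$. Let $\calC_K$ be the event that the two primal arcs of the screen are connected in $K$. We always assume that, in some configuration of $K$, an edge is pivotal for $\calC_K$. With $K$ unpinned, define
\[
I_K=\nu[f\,|\,\calC_K]-\nu[f\,|\,\calC_K^c],\qquad\xi_K=\nu[X_K^\inn\,|\,\calC_K^c],
\]
where $X_K^\inn$ lists the values at the two corners entering $K$. These quantities depend only on the pinned edges that are not in $K$.

\begin{lemma}\label{lem:cell}
If $\La_t(c)$ is unpinned, then $|Y(c)|\lesssim t^{-1/2}$. Moreover, for a cell $K$, whichever edges are pinned inside it:
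\begin{itemize}
\item[(i)] if $\La_t(c)\subset K$ is unpinned, then $|Y(c)|\lesssim|\xi_K|\,t^{-1/2}$; also $|Y(c)|\lesssim|\xi_K|$ for all $c$ in $K$;
\item[(ii)] if $e\in K$ is unpinned and $u_e=\Cov_\nu(\ind_{\calC_K},\omega_e)$, then $v_e=I_Ku_e$ and $v_e|\zeta_e|^2\gtrsim u_e^3\,I_K|\xi_K|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The configuration in $K$ affects $f$, $X_K^\inn$ and the law of the outside only through $\calC_K$. This gives $v_e=I_Ku_e$. Pin all edges of $K$ except one pivotal edge, and apply Lemmas~\ref{lem:prop} and~\ref{lem:green} to it. We find that $\nu[X_K^\inn\,|\,\calC_K]$ is the image of $\xi_K$ by a bounded real matrix, and that $|(\xi_K)_1\wedge(\xi_K)_2|\asymp I_K$.

Inside $K$, the observable is zero or, up to a sign determined in $K$, a coordinate of $X_K^\inn$. Hence $|Y|\lesssim|\xi_K|$ in $K$, and $\zeta_e=B\xi_K$ for a bounded real matrix $B$. If $I_K>0$, then \eqref{eq:green} gives $|\det B|\asymp u_e$. So $|\zeta_e|\gtrsim u_e|\xi_K|$, which proves (ii).

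Let $y$ be the real or imaginary part of $Y$, and define $H$ by $H(v)-H(u)=y(c)^2$. In an unpinned box, \eqref{eq:prop} says that $y$ is the projection of an s-holomorphic function. By \cite[Theorem 3.12]{CS}, $y(c)^2$ is at most $C/t$ times the oscillation of $H$ on $\La_t(c)$.

To bound this oscillation we use the maximum principle (compare \cite{Che}). Fix a level $\ell$ which is not a value of $H$, and call a corner \emph{active} if $H(u)<\ell<H(v)$. We claim that, at each edge, the active corners can be paired by passages $c\to c'$ belonging to a single state of the edge and having the sign of $y(c)y(c')$. This is clear at a pinned edge. At an unpinned edge, recall that $H$ is at least as large at primal vertices as at adjacent dual ones. There are two cases.
\begin{itemize}
\item Two corners are active. They are then adjacent, say $c$ incoming and $c'$ outgoing, and the other outgoing corner $c''$ satisfies $|y(c'')|<|y(c)|$. By \eqref{eq:prop}, $\sigma y(c')=\sqrt2\,y(c)\pm y(c'')$, where $\sigma$ is the sign of the passage.
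\item Four corners are active. A rotation by $\pi/4$ either keeps a vector in its quadrant or moves it to the next one. These two possibilities correspond to the two states of the edge.
\end{itemize}
The resulting paths contain no loop, since its sign would be $+1$. Thus, if a corner in $K$ is active, so is one of the two corners entering $K$. The oscillation of $H$ in $K$ is therefore at most $|Y_K^\inn|^2\lesssim|\xi_K|^2$. This proves (i), and the same argument in the whole disc proves the first claim.
\end{proof}

\section{Density of good boxes}\label{sec:good}

Let $S$ be a random set, independent of $\omega$, which contains each edge of some region independently with probability $\ep$. Its elements are called \emph{gates}. Let $\calF$ be generated by $S$ and the states of all other edges. Given $\calF$, the law of $\omega$ is an FK measure in which only the gates are unpinned, and screens refer to this measure. For a box $\La$, let $\calF_\La$ be generated by the same information outside $\La$.

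An event occurs \emph{potentially} if it occurs for some states of the gates. An edge is \emph{$t$-important} if it potentially has four arms to distance $t$.

\begin{lemma}\label{lem:menger}
If $2k+2$ arms do not potentially cross an annulus, then the annulus contains a screen with at most $2k$ corners which separates its two boundaries.
\end{lemma}

\begin{proof}
Consider the planar graph whose edges are the stretches of interface between gates, with the inside and the outside of the annulus each collapsed to a vertex. By planar duality, a minimal cut between these two vertices corresponds to a screen. A cut contains as many inward as outward stretches. If all cuts have size at least $2k+2$, Menger's theorem provides $k+1$ edge-disjoint inward paths. They prescribe consistent states for the gates that they visit, and these states produce $2k+2$ arms.
\end{proof}

In particular, a gate $e$ which is not $t$-important is surrounded, in $\La_t(e)$, by a screen with at most one primal and one dual arc. A primal or dual path which comes from outside, uses $e$ and leaves again can be \emph{rerouted} along this screen. It then avoids $e$ and uses no new gate.

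The next lemma is the analogue of a stability estimate of \cite{GPS}.

\begin{lemma}\label{lem:stab}
There is $\eta_0>0$ such that, if $\ep R^2\pi_4(R)\le\eta_0$, an edge is $R$-important with probability $\lesssim\pi_4(R)$.
\end{lemma}

\begin{proof}
Let $\tilde\pi(r,R)$ be the probability that $A_4(r,R)$ occurs potentially. Suppose that it does. If no gate $e\in\Ann(2r,R/2)$ is $|e|/8$-important, rerouting the arms shows that $A_4(2r,R/2)$ occurs in $\omega$. By \eqref{eq:MIX},
\[
\tilde\pi(r,R)\le C\pi_4(r,R)+C\sum_t\ep t^2\,\tilde\pi(1,t/8)\,\tilde\pi(r,t/4)\,\tilde\pi(4t,R),
\]
with dyadic $t\in[r,R]$ and the convention $\tilde\pi=1$ for empty annuli. We prove $\tilde\pi\le2C\pi_4$ by induction on $R$ and then downwards on $r$. By the induction hypothesis, quasi-multiplicativity and \eqref{eq:arms}, the sum is $\lesssim\ep R^2\pi_4(R)\,\pi_4(r,R)$. This closes the induction for $\eta_0$ small.
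\end{proof}

We now take $\omega$ with law $\mu$, possibly with some edges pinned outside the boxes under consideration. Fix a large $L$ and small $\delta,\kappa>0$. For a scale $s$, set $a_j=16s-j\delta s$ and $b_j=Ls+j\delta s$. The events $A_4(a_j,b_j)$ decrease with $j$. So there is a deterministic $j\in[1,1/\delta]$ such that
\begin{equation}\label{eq:radii}
\phi[A_4(a_{j-1},b_{j-1})\setminus A_4(a_{j+1},b_{j+1})]\le4\delta.
\end{equation}
Put $a=a_j$, $b=b_j$ and $\La=\La_a(z)$. All arm events below are centred at $z$.

\begin{definition}
The box $(z,s)$ is \emph{idle} if $A_4(a,b)$ does not occur potentially. It is \emph{good} if $A_6(a,b)$ does not occur potentially and
\begin{equation}\label{eq:gooddef}
\sum_{e\in\La_s(z)}\bbP[A_4(e,b)\,|\,\calF_\La]\ge\kappa s^2\pi_4(s).
\end{equation}
Otherwise it is \emph{bad}.
\end{definition}

These events are $\calF_\La$-measurable. By Lemma~\ref{lem:menger}, a good box has a cell $K\supset\La$ inside $\La_b(z)$, which we choose in an $\calF_\La$-measurable way. An edge $e\in\La_s(z)$ for which $A_4(e,b)$ occurs is pivotal for $\calC_K$. Write $\theta_s=\ep s^2\pi_4(s)$.

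\begin{lemma}[Bad boxes are rare]\label{lem:bad}
There are $c,C>0$ such that, for every large $L$, one may choose $\delta,\kappa,\eta>0$ with the following property. If $s$ is large and $\theta_s\le\eta$, then
\[
\bbP\big[(z,s)\text{ is bad}\,\big|\,\calF_{\La_{4Ls}(z)}\big]\le CL^{-2-c}.
\]
\end{lemma}

\begin{proof}
All probabilities are conditional, and we use \eqref{eq:MIX} to compare them with $\phi$. By Lemma~\ref{lem:stab}, the probability that some gate of $\La_b(z)$ is $\delta s/2$-important is at most $C(L,\delta)\eta$. Outside this event, rerouting shows that potential arms across $\Ann(a,b)$ yield actual arms across $\Ann(a_{j-1},b_{j-1})$. So, by \eqref{eq:arms} and \eqref{eq:radii}, apart from probability $CL^{-2-c}+C\delta+C(L,\delta)\eta$, a bad box satisfies $B\cap A_4(a-\delta s,b)$. Here $B$ is the event that \eqref{eq:gooddef} fails.

By definition of $B$, we have $\sum_e\bbP[B\cap A_4(e,b)]\le\kappa s^2\pi_4(s)$. Then \eqref{eq:sep} gives $\bbP[B\cap A_4(a-\delta s,b)]\le\delta+\kappa/\kappa_\delta$. Choose $\delta$ small, and then $\kappa$ and $\eta$.
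\end{proof}

From now on, $v_e$ and $\zeta_e$ refer to the conditional measure given $\calF$.

\begin{lemma}[Good boxes carry area]\label{lem:good}
Suppose that $\theta_s\le\eta$ and that each edge of $\La_s(z)$ is a gate with probability $\ep$. If $(z,s)$ is good, then, with constants depending on $L$,
\[
\bbE\Big[\sum_{e\in S\cap\La_s(z)}v_e|\zeta_e|^2\,\Big|\,\calF_\La\Big]\gtrsim\theta_sI_K|\xi_K|^2
\qquad\text{and}\qquad
\bbE\Big[\sum_{e\in S\cap\La_s(z)}v_e^2\,\Big|\,\calF_\La\Big]\gtrsim\theta_sI_K^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:FKG} and finite energy, $u_e\gtrsim\bbP[e\text{ is pivotal for }\calC_K\,|\,\calF]$. So \eqref{eq:gooddef} gives $\bbE[\sum u_e\,|\,\calF_\La]\gtrsim\theta_s$. A gate with $u_e>0$ is $s$-important, and by Lemma~\ref{lem:stab} the conditional expected number of such gates is $\lesssim\theta_s$. H\"older's inequality gives $\bbE[\sum u_e^3\,|\,\calF_\La]\gtrsim\theta_s$. Apply Lemma~\ref{lem:cell}(ii), using $u_e^2\ge u_e^3$ for the second bound.
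\end{proof}

\section{Hiding a boundary connection}\label{sec:two}

Let $\omega$ have law $\mu$, with $Q\supset\La_{(1+w)n}$ and with some edges outside $\La_{(1+w)n}$ pinned. Let $\calO$ be generated by $\omega$ outside $\La_n$, and take the gates in $\La_n$.

\begin{proposition}\label{prop:two}
For all $w,\delta>0$ there is $\lambda$ such that, for $n$ large and $\ep\ge\lambda\tau_n$,
\[
\bbE\big[(\bbE[f\,|\,\calF]-\bbE[f\,|\,\calO])^2\big]\le\delta,
\]
uniformly in $Q,x_1,x_2$ and the pinned edges.
\end{proposition}

Constants in this section may depend on $w$. Write $M=\bbE[f\,|\,\calF]$ and let $V$ be the quantity to be bounded. Let $Y^0,\zeta^0_e,v^0_e$ and $D_e$ refer to the conditional measure given $\calO$. For a function $\chi$ on the edges of $\La_n$, set $D_\chi=\sum_e\chi(e)D_e$. By the Green identity,
\begin{equation}\label{eq:V}
V=\bbE\big[M(f-\bbE[f\,|\,\calO])\big]=-\tfrac1{\sqrt8}\,\bbE[MD_1].
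\end{equation}
For a box $\La$, set
\[
I(\La)=\bbE[f\,|\,\calF_\La,\La\text{ open}]-\bbE[f\,|\,\calF_\La,\La\text{ closed}].
\]
This increases with $\La$, and is at most $I_K$ if $\La$ lies in a cell $K$. A \emph{bump} at $(z,s)$ is a $C/s$-Lipschitz function $\chi$ with values in $[0,1]$, supported in $\La_s(z)$.

\begin{lemma}\label{lem:bump}
Let $\chi$ be a bump at $(z,s)$ and $\La$ a box with $\La_{8s}(z)\subset\La\subset\La_n$. Then
\[
\big|\bbE[MD_\chi\,|\,\calF_\La]\big|\lesssim I(\La)\,s^{-3/2}\sum_{c\in\La_{2s}(z)}|Y^0(c)|.
\]
If $\La$ lies in an $\calF_\La$-measurable cell $K$, the right-hand side may be multiplied by $|\xi_K|$.
\end{lemma}

\begin{proof}
Condition on $\calF_\La$ and $S$. Let $M_*$ be the value of $M$ when all edges of $\La$, including gates, are pinned open. It is constant and $D_\chi$ has mean zero, so we may replace $M$ by $M-M_*$. Summation by parts gives
\[
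D_\chi=\sum_c(\chi(c_-)-\chi(c_+))\,X(c)\wedge Y^0(c),
\]
where the corner $c$ leads from the edge $c_-$ to the edge $c_+$. It is thus enough to prove that $|\bbE[(M-M_*)X(c)]|\lesssim I(\La)s^{-1/2}$.

Let $M_t$ be the value of $M$ when $\La_t(c)$ is pinned open. Telescope along $M,M_1,M_2,M_4,\dots$, up to $t\asymp s$, and then to $M_*$. The difference $M_{2t}-M_t$ does not depend on $\La_t(c)$ and lies in $[0,I(\La_{2t}(c))]$. By Lemma~\ref{lem:inf}, applied to a normalisation of $\bbE[f\,|\,\omega_\La]$, its mean is $\lesssim(t/s)I(\La)$. By Lemma~\ref{lem:cell}, the expectation of $X(c)$ given $\omega$ on $\La\setminus\La_t(c)$ is $O(t^{-1/2})$, and $O(|\xi_K|t^{-1/2})$ in a cell. The first and last differences obey the same bounds with $t=1$ and $t=s$. Finally $\sum_t(t/s)t^{-1/2}\lesssim s^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Removing gates increases $V$. We may therefore lower $\ep$ and shrink the region containing the gates. Let $d(e)$ be the distance from $e$ to $\partial\La_n$. We will choose lengths $s\ll t\ll d_*\ll wn$, all of order $n$, and keep only the gates with $d(e)\ge d_*$.

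Take a $C/t$-Lipschitz partition of unity $\psi_1+\dots+\psi_4=1$ on $\La_n$, with supports in
\[
\{d\le2t\},\qquad\{t\le d\le d_*-t\},\qquad\{|d-d_*|\le2t\},\qquad\{d\ge d_*+t\}
\]
respectively. We bound the four corresponding terms of \eqref{eq:V}. Recall that $|Y^0(c)|\lesssim(1+d(c))^{-1/2}$ by Lemma~\ref{lem:cell}, and that $\bbE[I(\La_\rho(z))]\lesssim\rho/n$ by Lemma~\ref{lem:inf}.

\medskip\noindent\textbf{The terms $\psi_1$ and $\psi_3$.} Split $\psi_3$ into $O(n/t)$ bumps of scale $t$. By Lemma~\ref{lem:bump}, each contributes $\lesssim(t/n)(t/d_*)^{1/2}$.

Split $\psi_1$ into Whitney bumps: $O(n/\rho)$ bumps of scale $\rho$ at distance of order $\rho$ from $\partial\La_n$, for each dyadic $\rho\lesssim t$. There is no gate within distance $d_*/2$ of such a bump. So $I(\La_{8\rho}(z))$ vanishes unless four arms of $\omega$ reach that distance, and it is at most $I(\La_{d_*}(z))$. The bump contributes $\lesssim\pi_4(\rho,d_*)\,d_*/n$. The $O(n)$ edges at bounded distance from $\partial\La_n$ obey this bound individually, with $\rho=1$, since $D_e$ is bounded and has conditional mean zero. By \eqref{eq:arms},
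\begin{equation}\label{eq:13}
|\bbE[MD_{\psi_1}]|+|\bbE[MD_{\psi_3}]|\lesssim(t/d_*)^c.
\end{equation}

\medskip\noindent\textbf{The term $\psi_2$.} Split $\psi_2$ into bumps of scale $s$ and let $\Sigma=\{t/2\le d\le d_*-t/2\}$. By Lemma~\ref{lem:bump},
\[
|\bbE[MD_{\psi_2}]|\lesssim s^{-3/2}\sum_{e\in\Sigma}\bbE\big[|\zeta_e^0|\,I(\La_{20s}(e))\big].
\]
For $e\in\Sigma$, the box $\La'=\La_{t/4}(e)$ lies in $\La_n$ and contains no gate. Reveal $\calF_{\La'}$ and explore the flower domain from $\La'$ to $\La_{20s}(e)$. If it has at most two petals, then $I(\La_{20s}(e))=0$. For a small enough separation parameter, the event that it has at least six petals or is not separated has conditional probability $\lesssim(s/t)^2$. On this event we use the bound $I(\La')$.

Otherwise the flower domain is a separated cell $K$. By \eqref{eq:boost}, the conditional covariance of $f$ and $\omega_e$ is then $\gtrsim I_K/s$, with a constant depending on $t/s$. By \eqref{eq:FKG}, this case contributes at most
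\[
\min\{Csv_e^0,\ \bbE[I(\La')\,|\,\calO]\}\le\big(Csv_e^0\,\bbE[I(\La')\,|\,\calO]\big)^{1/2}
\]
to $\bbE[I(\La_{20s}(e))\,|\,\calO]$. Since $|\Sigma|\lesssim nd_*$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:2}
|\bbE[MD_{\psi_2}]|\lesssim\frac{d_*}t\Big(\frac st\Big)^{1/2}+C\Big(\frac{d_*}t,\frac ts\Big)\Big(\bbE\sum_{e\in\Sigma}v_e^0|\zeta_e^0|^2\Big)^{1/2}.
\end{equation}
Fix $t/d_*$ small and then $s/t$ small. Consider many values of $d_*/n$ for which the sets $\Sigma$ are disjoint. By Lemma~\ref{lem:area}, the last expectation in \eqref{eq:2} is small for one of them. So we may choose $d_*\ge c(\delta,w)n$ such that \eqref{eq:13} and \eqref{eq:2} add up to at most $\delta$, for every $\ep$. From now on, constants may depend on $\delta$.

\medskip\noindent\textbf{Choice of $\ep$.} Set $A(\ep)=\bbE\sum_{e\in S}v_e^2$. Revealing one gate $e$ increases the conditional second moment of $M$ by $v_e^2/\Var(\omega_e\,|\,\calF)$. Russo's formula thus gives $-\ep V'(\ep)\ge A(\ep)$. As $V\le1$, there is $\ep\in[\sqrt\lambda\,\tau_n,\lambda\tau_n]$ with
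\begin{equation}\label{eq:A}
A(\ep)\le2/\log\lambda.
\end{equation}

\medskip\noindent\textbf{The term $\psi_4$.} Let $L$ be a large absolute constant and let $\eta$ be given by Lemma~\ref{lem:bad}. Choose $r$ such that $\theta_r\asymp\eta$ and $\theta_\rho\le\eta$ for all $\rho\le r$. By \eqref{eq:arms}, $r/n$ is bounded below for fixed $\lambda$, and is small when $\lambda$ is large. In particular we may assume that $10Lr\le t$. Set $s_k=rL^{-k}$. Again by \eqref{eq:arms},
\begin{equation}\label{eq:theta}
\theta_{s_k}\gtrsim s_k/r.
\end{equation}

Let $(\chi_{k,z})_{z\in s_k\bbZ^2}$ be a partition of unity by bumps at $(z,s_k)$. A \emph{chain} of length $k$ is a sequence $z_0,\dots,z_k$ for which $\chi=\psi_4\prod_{j\le k}\chi_{j,z_j}$ is non-zero. This function is a bump at $(z_k,s_k)$. A chain has $O(L^2)$ extensions by one step, and each $z_k$ ends at most $25^k$ chains. Fix $L$ so large that the number of extensions, multiplied by the bound of Lemma~\ref{lem:bad}, is at most $1/100$.

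Decompose $D_{\psi_4}$ over the chains of length $0$. Whenever the last box $(z_k,s_k)$ of a chain is bad, decompose its term $D_\chi$ further over the extensions of the chain. Stop at the last level $k_*$ with $s_{k_*}\ge\sqrt n$. For a chain of length $k$, let $B$ be the event that its first $k$ boxes are bad. This event is measurable outside $\La_{4Ls_k}(z_k)$. Applying Lemma~\ref{lem:bad} repeatedly, we get for each $z_0$
\begin{equation}\label{eq:chains}
\sum_{z_1,\dots,z_k}\bbP\big[B\,\big|\,\calF_{\La_{4Lr}(z_0)}\big]\le100^{-k}.
\end{equation}

By Lemma~\ref{lem:bump}, the chains reaching level $k_*$ contribute $\lesssim(n/r)^2100^{-k_*}$, which tends to $0$ as $n\to\infty$. Chains stopped at an idle box contribute nothing, since $I(\La)=0$ there. As $|Y^0|\lesssim n^{-1/2}$ near the support of $\psi_4$, the chains stopped at a good box of level $k$ contribute at most a constant times
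\[
T_k=(s_k/n)^{1/2}\sum_{\text{chains}}\bbE\big[\ind_B\ind_{\rm good}\,I_K|\xi_K|\big].
\]
Lemmas~\ref{lem:good} and~\ref{lem:area} give
\[
\sum_{\text{chains}}\bbE\big[\ind_{\rm good}I_K|\xi_K|^2\big]\lesssim25^k/\theta_{s_k}.
\]
By Cauchy--Schwarz and \eqref{eq:theta}, it follows that
\begin{equation}\label{eq:Tk}
T_k^2\lesssim25^k\,\frac rn\sum_{\text{chains}}\bbE\big[\ind_B\ind_{\rm good}I_K\big].
\end{equation}

We bound the last sum in two ways. First, $I_K\le I(\La_{4Lr}(z_0))$, whose mean is $\lesssim r/n$, and there are $O((n/r)^2)$ choices of $z_0$. With \eqref{eq:chains}, this gives $T_k^2\lesssim4^{-k}$. Second, Cauchy--Schwarz and Lemma~\ref{lem:good} bound the sum by a constant times
\[
25^k\,\frac n{s_k}\Big(\sum_{z_k}\bbE[\ind_{\rm good}I_K^2]\Big)^{1/2}\lesssim25^k\,\frac n{s_k}\Big(\frac{A(\ep)}{\theta_{s_k}}\Big)^{1/2}.
\]
Altogether
\[
T_k\lesssim\min\{2^{-k},\,C^kA(\ep)^{1/4}\},
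\]
with constants independent of $\lambda$. By \eqref{eq:A}, $\sum_kT_k$ is as small as we wish for $\lambda$ large. Together with \eqref{eq:V}, this concludes the proof.
\end{proof}

\section{Hiding a crossing}\label{sec:general}

Let $Z$ be a fixed finite union of unit squares of the lattice, dilated by $n$. It is a union of squares of the grid $n\bbZ^2$. A \emph{crossing event} is the event that two disjoint unions of sides of these squares are connected inside a union of squares of $Z$. Given $w<1/10$, the \emph{core} of a square consists of its edges at distance at least $wn$ from its boundary. We take the gates in the cores. Let $\calO_Z$ be generated by the edges outside $Z$ or within distance $wn$ of $\partial Z$.

\begin{proposition}\label{prop:general}
For every $\delta>0$ there are $w,\lambda>0$ such that the following holds for $n$ large and $\ep=\lambda\tau_n$. For any FK measure in which the $n$-neighbourhood of $Z$ is unpinned, and any indicator $h$ of a crossing event,
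\[
\bbE\big|\bbE[h\,|\,\calF]-\bbE[h\,|\,\calO_Z]\big|\le\delta.
\]
Moreover, there is an $\calF$-measurable set $W$ of $wn$-important gates such that $\bbE|W|$ is bounded in $n$ and $\bbE[h\,|\,S,\omega\text{ off }W]=\bbE[h\,|\,\calF]$.
\end{proposition}

\begin{proof}
Let $\calG$ be generated by all edges outside the cores, so that $\calO_Z\subset\calG\subset\calF$. We first show, in the spirit of \cite{SchSmi}, that the thin strips between cores carry little information.

\medskip\noindent\textbf{From $\calO_Z$ to $\calG$.} Put $t=wn$ and cover the strips by boxes $\La_t(z)$ centred on the grid lines at spacing $t$. Reveal the strips one box at a time. The martingale increment of $h$ at a box is at most its influence $I_z$, computed given the edges already revealed outside it. Let $d\ge4t$ be the distance from $z$ to the nearest grid vertex. By the four-arm and half-plane three-arm bounds, Lemma~\ref{lem:inf} applies and gives $\bbE[I_z]\lesssim t/d$. We claim that
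\begin{equation}\label{eq:screening}
\bbP[I_z>C(t/d)^c]\lesssim(t/d)^2.
\end{equation}

Couple the two measures defining $I_z$ monotonically, by exploring the cluster of the box in the larger one. This shows that $I_z$ is at most the conditional probability that the open box is connected to distance $d/2$. Hence $I_z\le\prod_\rho(1-p_\rho)$, where $\rho$ ranges over the values $8^it\in[8t,d/8]$. Here $p_\rho$ is the probability of a dual circuit in $z+\Ann(\rho,2\rho)$, under the wired measure on $z+\Ann(\rho/2,4\rho)$, given the revealed edges of that annulus.

These edges lie in a strip of width $2t$, say horizontal. For small $\alpha$, let $E$ be the event that both rectangles $z\pm[\rho,2\rho]\times[-2\alpha\rho,2\alpha\rho]$ have vertical dual crossings. By RSW, its probability tends to $1$ as $\alpha\to0$. So its conditional probability given the revealed edges is at least $1/2$, except with probability $o_\alpha(1)$. Dual paths at height at least $\alpha\rho$ above and below $z$ can complete any such crossings into a circuit. If $\alpha\rho\ge2t$, they have conditional probability at least $c(\alpha)$. By FKG, $p_\rho\ge c(\alpha)/2$ except with probability $o_\alpha(1)$. By monotonicity, this also holds for the true law given the other annuli. For $\alpha$ small, a binomial estimate yields \eqref{eq:screening}.

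Thus $\bbE[I_z^2]\lesssim(t/d)^{1+c}$. The same coupling and RSW also give $\bbE[I_z^2]\le\bbE[I_z]\lesssim w^c$ for every $z$. Summing over $z$,
\[
\bbE\big[(\bbE[h\,|\,\calG]-\bbE[h\,|\,\calO_Z])^2\big]\le C(Z)\sum_{j\ge1}\min\{w^c,j^{-1-c}\}.
\]
We fix $w$ so that this is at most $\delta^2/4$.

\medskip\noindent\textbf{From $\calG$ to $\calF$.} The \emph{ring} of a square $Q$ consists of its edges within distance $wn/2$ of $\partial Q$. Condition on all rings and on the outside of $Z$. The \emph{terminals} of $Q$ are the clusters of its ring which cross the ring. By RSW their total number is tight, so we may assume that it is at most a constant $k$.

Let $\Pi_Q$ be the partition of the terminals given by the connections in $Q$. Then $h$ is a function of $\Pi=(\Pi_Q)_Q$. The conditional measure is the product of the measures $\phi^0_Q$ with pinned rings, reweighted by a function of $\Pi$ lying between $2^{-k}$ and $2^k$. Such a reweighting preserves the property that $\Pi$ is nearly independent of $\calF$ given $\calG$, in expected total variation. It is therefore enough to prove this property for a single square under $\phi_Q^0$.

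For two terminals, choose a vertex of $\partial Q$ in each. Proposition~\ref{prop:two}, with the core in the role of $\La_n$, shows that their connection is nearly independent of $\calF$ given $\calG$. This passes from $\mu$ to $\phi_Q^0$ by another bounded reweighting.

Let $F$ be the number of connected pairs of terminals, and let $g$ be the indicator of an increasing event for $\Pi_Q$. Then $F-g$ is increasing. By FKG, conditionally on $\calG$ and $S$,
\[
\Var(\bbE[g\,|\,\calF])\le\Cov(\bbE[g\,|\,\calF],\bbE[F\,|\,\calF]).
\]
The right-hand side is small on average for $\lambda$ large. The functions $g$ span all functions of $\Pi_Q$, so the first statement follows.

\medskip\noindent\textbf{The set $W$.} In each square $Q$, contract the revealed open edges and delete the revealed closed ones. Let $W$ consist of the gates which lie on a simple path between two distinct contracted vertices meeting $\partial Q$. The other gates form pieces attached to the rest through at most one vertex. They are independent of the gates of $W$ and do not affect $h$.

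A gate of $W$ is potentially pivotal for a connection between two points of $\partial Q$, so it is $wn$-important. Lemma~\ref{lem:stab}, with $R$ a small multiple of $n$, bounds $\bbE|W|$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

We work with the dynamics for $\phi_N$, with $N$ much larger than all scales involved. All bounds are uniform in $N$, and so pass to $(\omega_t)$.

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
By the arm estimates of Section~\ref{sec:background}, the expected number of pivotal edges for $h=h_n$ is $\lesssim1/\tau_n$. The expected number of changes of $h$ before time $t$ is thus $\lesssim t/\tau_n$. This proves the second statement.

For the first, fix $\delta>0$ and apply Proposition~\ref{prop:general} to $Z=\La_{Kn}$. For $K$ large, \eqref{eq:MIX} gives $\bbE|M-\phi_N[h]|\le2\delta$, where $M=\bbE[h\,|\,\calF]$. Set $g=P_th-\phi_N[h]$. Then $|g|\le1$, and $\calE(g)\lesssim1/t$ by the spectral theorem. We have
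\[
0\le\Cov(h(\omega_0),h(\omega_t))=\bbE[gh]\le2\delta+\bbE\big[\Cov(g,h\,|\,S,\omega\text{ off }W)\big].
\]
Choose $m$ with $\bbP[|W|>m]\le\delta$. When $|W|\le m$, finite energy provides a Poincar\'e inequality on $\{0,1\}^W$ with a constant $C_m$. Since $W\subset S$ and $S$ is independent of $\omega$,
\[
\bbE\big[\ind_{|W|\le m}\Var(g\,|\,S,\omega\text{ off }W)\big]\le C_m\,\bbE\sum_{e\in S}(\nabla_eg)^2\le C_m\,\lambda\tau_n\,\calE(g).
\]
The covariance is therefore at most $3\delta+C(\delta)(\tau_n/t)^{1/2}$.
\end{proof}

For Theorem~\ref{thm:dim}, we transport $\phi_N$ to measures supported on longer and longer arms.

\begin{lemma}\label{lem:transport}
For every small $\gamma>0$ there are $\ell,C$ and functions $\rho_K\ge0$, $K\ge0$, with the following properties. Set $R_K=2^{K\ell}$. The functions $\rho_K$ have a common mean, at least $1/2$, and $\rho_K$ vanishes unless $\La_2$ is connected to $\partial\La_{R_K}$. Moreover, for every function $g$,
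\begin{equation}\label{eq:transport}
\rho_K\le CR_K^{\frac18+\gamma}\qquad\text{and}\qquad\phi_N[(\rho_{K+1}-\rho_K)g]^2\le CR_K^{\frac18-\frac{13}{24}+2\gamma}\,\calE(g).
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega\sim\phi_N$. Give the edges independent uniform labels, and let $S(\ep)$ be the set of edges with label at most $\ep$. We use two operations. The first always succeeds but costs a constant per dyadic scale. The second has the optimal cost and succeeds most of the time.

\medskip\noindent\textbf{Forcing a scale.} Let $G_j$ be the event that $\Ann(2^j,2^{j+1})$ contains an open circuit and $A_1(2^j,2^{j+2})$ occurs. For $m\ge128$ a power of two, set $t=2^j/m$ and use the gates of $S(\lambda_0\tau_t)$ in $\Ann(2^{j-1},2^{j+3})$. Consider the points $z\in t\bbZ^2$ for which $\La_{8t}(z)$ lies in this annulus.

Call $z$ \emph{light} if $\La_{2t}(z)$ contains at most $N_0$ gates that are $t/4$-important. Call it \emph{successful} if, in addition, opening these gates creates an open circuit in $z+\Ann(t,2t)$. By Proposition~\ref{prop:general} and RSW, for $\lambda_0$ large, a circuit in $z+\Ann(5t/4,7t/4)$ occurs potentially with high probability. Reroute it around the gates that are not important. With Lemma~\ref{lem:stab}, this shows that $z$ is successful with probability as close to $1$ as we wish, for suitable $\lambda_0,N_0$ and all $t\ge t_0$.

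Let $W_{j,m}$ be the union of the above sets of important gates over the light points. If $t<t_0$, declare all edges of the annulus to be gates and put them all in $W_{j,m}$. In both cases $|W_{j,m}|\lesssim m^2$, and $W_{j,m}$ is determined by the labels and by $\omega$ off the gates. Let $m_j$ be the least $m$ with $\omega\cup W_{j,m}\in G_j$. A Peierls argument with \eqref{eq:MIX} gives
\begin{equation}\label{eq:tail}
\bbP[m_j>m]\le Ce^{-cm},
\end{equation}
also conditionally on everything outside $\Ann(2^{j-1},2^{j+3})$. To \emph{force} the scale $j$ is to open $W_{j,m_j}$, always computed from the original configuration $\omega$.

\medskip\noindent\textbf{Resampling a block.} Fix $\delta$ small and then $\ell$ large, in terms of $\gamma$. Block $k$ consists of the scales $j\in[k\ell,(k+1)\ell)$. A scale within distance $3$ of $\ell\bbZ$ is called a \emph{gluing scale}. With $n=R_k$, set
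\[
Z_k=\Ann(2n,2^{\ell-1}n),\qquad H_k=A_1(4n,2^{\ell-2}n).
\]
Let $S_k$ be the set of edges of $S(\lambda_1\tau_n)$ in the cores of $Z_k$. Let $p_k$ be the conditional probability of $H_k$ given $\omega$ off $S_k$, under the free measure on $\Ann(n,2^\ell n)$. It is increasing in $\omega$.

By \eqref{eq:MIX}, the conditional probability of $H_k$ given $\calO_{Z_k}$ is at least $2c_02^{-\ell/8}$, with $c_0$ absolute. By Proposition~\ref{prop:general}, for suitable $w$ and $\lambda_1$, we have $p_k\ge c_02^{-\ell/8}$ with high probability under the free measure. By monotonicity, the same holds under any boundary conditions.

Call the block \emph{regular} if the following three conditions hold:
\begin{itemize}
\item $p_k\ge c_02^{-\ell/8}$;
\item $m_j\le m_0$ for the gluing scales around $k\ell$ and $(k+1)\ell$;
\item at most $N_1$ edges of $S_k$ are $wn$-important relative to the gates $S(\lambda_2\tau_n)$.
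\end{itemize}
Here $\lambda_2\ge\lambda_1$ is so large that $S(\lambda_2\tau_n)$ contains the gates used at those gluing scales. By \eqref{eq:tail} and Lemma~\ref{lem:stab}, we may choose $m_0$ and $N_1$ so that, for $k$ large, the block is regular with probability at least $1-\delta$. This also holds conditionally on everything outside $\Ann(2^{-5}n,2^{\ell+7}n)$. The first few blocks are declared irregular.

We force all gluing scales and all scales of irregular blocks. Each regular block is then \emph{resampled}, as follows. Let $W\subset S_k$ be the set of Proposition~\ref{prop:general} for the current configuration; it has at most $N_1$ elements. The conditional law of the edges of $W$ given all others is dominated by the same law conditioned on $H_k$. Update $W$ according to an increasing coupling of these two laws. The event $H_k$ has conditional probability at least $p_k$, and $W$ does not depend on the states in $S_k$. So this operation maps a measure bounded by $D\phi_N$ to a measure bounded by $c_0^{-1}2^{\ell/8}D\phi_N$.

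Let $\omega^{(K)}$ be obtained by performing the forcings of the scales $j\le K\ell+3$, and then resampling the regular blocks $k<K$. Edges are only opened, so $\omega^{(K)}$ connects $\La_2$ to $\partial\La_{R_K}$. Forced circuits on both sides of $Z_k$ isolate the resampling of block $k$ from the rest. We may therefore obtain $\omega^{(K+1)}$ from $\omega^{(K)}$ by performing the new forcings and the resampling of block $K$.

\medskip\noindent\textbf{The density.} Fix the labels. Fix also the \emph{pattern}, meaning the list of regular blocks and the values $m_j$ at the forced scales $j\le K\ell+3$. On configurations with this pattern, the forcing map has at most $\exp(C\sum m_j^2)$ preimages.

Indeed, order the forced scales by decreasing density of gates. In the annulus of the first scale, every modified edge is one of its gates. So its set $W_{j,m_j}$ can be read from the image. Guess the original states on this set and pass to the next scale. By finite energy, the image measure is thus at most $\exp(C'\sum m_j^2)\phi_N$.

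For a large absolute constant $C_1$, define the cost of block $k$ as
\[
c_k=\tfrac\ell8\log2+C_1\Big(1+\sum_{j\text{ forced in block }k}m_j^2\Big).
\]
By \eqref{eq:tail} and Cauchy--Schwarz, for $k$ large, its conditional mean given the costs of the blocks $k'\le k-2$ is at most
\[
\tfrac\ell8\log2+C+C\ell\sqrt\delta\le(\tfrac18+\tfrac\gamma2)\,\ell\log2.
\]
Its conditional variance is bounded. Apply the martingale law of large numbers to even and odd blocks separately, and use \eqref{eq:tail} again. For a large $B$, the event
\[
\Omega=\Big\{\sum_{k\le K}c_k\le B+(\tfrac18+\gamma)\log R_K\text{ for all }K,\quad m_j\le B+j^{1/3}\text{ for all }j\Big\}
\]
has probability at least $1/2$. Here we only consider blocks lying well inside $\La_N$.

Define $\rho_K$ by $\phi_N[\rho_Kg]=\bbE[g(\omega^{(K)})\ind_\Omega]$. We sum the density bounds over all patterns. The constant $C_1$ absorbs this sum, because $\sum_{m\ge1}e^{-m^2}<1$. Given the labels, the law of $\omega^{(K)}$ on $\Omega$ is therefore at most $CR_K^{1/8+\gamma}\phi_N$. This is the first bound of \eqref{eq:transport}.

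\medskip\noindent\textbf{The increments.} On $\Omega$, we pass from $\omega^{(K)}$ to $\omega^{(K+1)}$ by opening $O(K+1)$ edges one at a time. Each of them has label at most $\ep_K=R_K^{-13/24+o(1)}$. Given the labels, the law of each intermediate configuration is again at most $CR_K^{1/8+\gamma}\phi_N$. During the forcings, this follows from the same count of preimages. During the resampling, it follows from $|W|\le N_1$ and finite energy.

The expected square of the change of $g$ at one step is thus at most
\[
CR_K^{1/8+\gamma}\sum_e\bbP[e\in S(\ep_K)]\,\phi_N[(\nabla_eg)^2]\le CR_K^{1/8+\gamma}\,\ep_K\,\calE(g).
\]
Summing over the steps gives the second bound of \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By quasi-multiplicativity and the arm estimates, $A_1(1,R)$ has on average $\lesssim\pi_1(R)/\tau_R$ pivotal edges. It therefore occurs at some time of an interval of length $\tau_R$ with probability $\lesssim\pi_1(R)$. The times in $[0,1]$ at which it occurs are covered by $O(\pi_1(R)/\tau_R)=\tau_R^{-10/13+o(1)}$ such intervals on average. This gives the upper bound.

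For the lower bound, fix $0<\beta<10/13$ and apply Lemma~\ref{lem:transport} with $\gamma$ small. Let $\sigma_K$ be the spectral measure of $u_K=\rho_{K+1}-\rho_K$, so that $\phi_N[u_KP_tu_K]=\int e^{-xt}d\sigma_K(x)$. By \eqref{eq:transport},
\[
\int d\sigma_K\lesssim R_K^{\frac18+2\gamma}\qquad\text{and}\qquad\int x^{-1}d\sigma_K\lesssim R_K^{\frac18-\frac{13}{24}+2\gamma}.
\]
H\"older's inequality yields
\[
\int_0^\infty t^{-\beta}\phi_N[u_KP_tu_K]\,dt=\Gamma(1-\beta)\int x^{\beta-1}d\sigma_K\lesssim R_K^{\frac18+2\gamma-\frac{13}{24}(1-\beta)}.
\]
The exponent is negative for $\gamma$ small. By the triangle inequality, $\int_0^1t^{-\beta}\phi_N[\rho_KP_t\rho_K]\,dt$ is bounded in $K$.

The random measure $\rho_K(\omega_t)\,dt$ on $[0,1]$ thus has expected mass at least $1/2$ and bounded expected $\beta$-energy. Its squared mass is at most its energy. Let $\mathcal T_K$ be the closure of the set of $t\in[0,1]$ at which $\La_2$ is connected to $\partial\La_{R_K}$. By the Paley--Zygmund and Markov inequalities, with probability at least $c$, the set $\mathcal T_K$ supports a probability measure of $\beta$-energy at most $C$. The constants do not depend on $K$ or $N$, so the same holds for the dynamics on $\bbZ^2$.

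These events decrease with $K$. On their intersection, a weak limit of the measures has finite energy and is supported on $\bigcap_K\mathcal T_K$. By Frostman's criterion, this set has dimension at least $\beta$. Apart from the countably many update times, each of its points is a time with an infinite cluster.

Finally, the dimension of the set of exceptional times is a translation-invariant function of the independent clocks and uniform variables attached to the edges. It is therefore almost surely constant, and this constant is at least $\beta$. Let $\beta$ tend to $10/13$.
\end{proof}

\end{document}
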